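\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{M}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\epf}{\hfill{$\square$}\medskip}
\newcommand{\rem}[1]{\medskip\noindent\textsc{Remark #1.}}

\begin{document}

\title[Graphical condensation modulo four]{Graphical condensation modulo four: Recognizing Pfaffian and Birkhoff--von Neumann graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a randomized polynomial time algorithm that decides whether an arbitrary graph is Pfaffian, and finds a Pfaffian orientation when there is one. We also recognize in randomized polynomial time the Birkhoff--von Neumann graphs, and hence the solid bricks. The proofs start from Ciucu's parity variant of graphical condensation, and keep the remainder that appears when its hypothesis fails. Modulo four, such remainders are computable generating functions for the obstructions we need to detect.
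\end{abstract}

\maketitle

\section{Introduction}

Kasteleyn \cite{Kas} showed that the perfect matchings of a planar graph can be counted by a single Pfaffian. Let $G$ be a graph on the vertices $1,\dots,n$, with $n$ even, and give each edge $e$ a weight $x_e$. An orientation of $G$ defines a skew-symmetric matrix $K$, with $K_{uv}=x_{uv}=-K_{vu}$ for each edge directed from $u$ to $v$, and zeros elsewhere. Its Pfaffian is a sum
\begin{equation}
\Pf K=\sum_{\mu}\pm\prod_{e\in\mu}x_e
\label{eaa}
\end{equation}
over the perfect matchings $\mu$ of $G$. The orientation is called {\it Pfaffian} if all the signs in \eqref{eaa} agree, and $G$ is called Pfaffian if it has such an orientation. Planar graphs are Pfaffian, while $K_{3,3}$ is not. Can one tell efficiently whether a given graph is Pfaffian?

For bipartite graphs this is P\'olya's permanent problem, which is equivalent to the even directed cycle problem \cite{VY}. Little \cite{LitTwo} found the obstructions in this case, and a polynomial time algorithm was obtained by Robertson, Seymour and Thomas \cite{RST} and by McCuaig \cite{McC}. Near-bipartite graphs were treated by Fischer and Little \cite{FL} and by Miranda and Lucchesi \cite{ML}. These results rest on structure theory, and the general case has resisted this approach; in particular, Norine and Thomas \cite{NT} found infinitely many minimally non-Pfaffian graphs. The general problem is in co-NP \cite{VY}, but to our knowledge no polynomial time algorithm for it, deterministic or randomized, has been given (see the survey \cite{Tho} and the book \cite{LM}).

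A second recognition problem of matching theory has been in the same state. A graph with a perfect matching is called {\it Birkhoff--von Neumann} if the polytope
\begin{equation}
\Big\{z\in\mathbb R^{E(G)}:\ z\geq0,\ \ \sum_{e\ni v}z_e=1\ \text{ for all vertices }v\Big\}
\label{eab}
\end{equation}
is the convex hull of its perfect matchings. Bipartite graphs have this property. A characterization by Balas \cite{Bal} puts the problem in co-NP, and de Carvalho, Lucchesi and Murty \cite{CLM} showed that a brick\footnote{ A brick is a 3-connected graph that has a perfect matching after any two vertices are deleted. It is solid if its vertices cannot be split into two sets, each of size at least three, so that contracting either set gives a graph in which every edge lies in a perfect matching.} is Birkhoff--von Neumann if and only if it is solid. The complexity of recognizing these graphs is posed as an open problem in \cite{CKWL} and \cite{LM}.

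In this paper we solve both problems in randomized polynomial time (see Theorems \ref{tbd} and \ref{tbe}). The algorithms have one-sided error and use no structure theory. Whether the randomness can be removed remains open.

Our starting point is Ciucu's variant \cite{Ciu} of Kuo's graphical condensation \cite{KuoOne}\cite{KuoTwo}. Kuo's identity requires four vertices on a face of a planar graph. Ciucu sorted the superpositions of two matchings by the {\it parity} of the lengths of their paths. He found that in any graph, planar or not, an identity with all signs positive holds as soon as paths of the wrong parity are absent. We use this in the opposite direction: the failure of such an identity detects the superpositions that spoil it. The difficulty is that the terms of the identity count perfect matchings in an arbitrary graph, which is \#P-hard. However, the remainder is twice a generating function of the offending superpositions, so it is already visible modulo four, where matchings can be counted.

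Dividing by two and then working in characteristic two is an idea of Bj\"orklund and Husfeldt \cite{BH}, who combined it with Valiant's computation of permanents modulo powers of two \cite{Val} to find shortest pairs of disjoint paths. Hirai and Namba \cite{HN} extended the method to hafnians. The closest earlier work we know is that of Bj\"orklund, Husfeldt and Kaski \cite{BHK}, who use the difference between a permanent and a determinant to find shortest even directed cycles; this covers the bipartite case of the Pfaffian problem. A test for a given orientation of a general graph could also be derived from \cite{HN}, but we have not seen this consequence drawn. Our argument is direct and does not use these results.

\section{Statement of main results}

Throughout, $G$ is a simple graph on the vertices $1,\dots,n$, with $n\geq2$ even and with $m$ edges. The edge weights $x_e$ are independent indeterminates, and $x_{uv}=0$ if $uv$ is not an edge. For a subgraph $A$ we write $x^A$ for the product of the weights of its edges. We denote by $\M(H)$ the sum of $x^\mu$ over the perfect matchings $\mu$ of a graph $H$, and we abbreviate
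\[
\M=\M(G),\qquad \M_{ab}=\M(G\setminus\{a,b\}),\qquad \M_{abcd}=\M(G\setminus\{a,b,c,d\}).
\]
Congruences between polynomials are meant coefficient by coefficient.

We begin with the condensation identities. Fix distinct vertices $a,b,c,d$. A {\it configuration} is a spanning subgraph $\omega$ of $G$ whose components are two paths joining $a,b,c,d$ in pairs, some cycles of even length, and some single edges, which we call doubled edges. Its weight $\wt(\omega)$ is the product of the weights of its edges, with each doubled edge counted twice. Let $\gamma(\omega)$ be its number of cycles. Since $n$ is even, the lengths of the two paths have the same parity. Define
\[
O_{ab|cd}=\sum_\omega 2^{\gamma(\omega)}\wt(\omega),
\]
where the sum is over the configurations whose paths join $a$ to $b$ and $c$ to $d$ and have odd length. Define $E_{ab|cd}$ in the same way, using paths of even length.

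\begin{theo}
\label{tba}
For any graph $G$ and any distinct vertices $a,b,c,d$ we have
\begin{align}
\M_{ab}\M_{cd}+\M_{ac}\M_{bd}+\M_{ad}\M_{bc}-\M\,\M_{abcd}
&=2\,(E_{ab|cd}+E_{ac|bd}+E_{ad|bc}),
\label{eba}\\
\M\,\M_{abcd}+\M_{ac}\M_{bd}+\M_{ad}\M_{bc}-\M_{ab}\M_{cd}
&=2\,(E_{ab|cd}+O_{ac|bd}+O_{ad|bc}),
\label{ebb}\\
\M\,\M_{abcd}+\M_{ab}\M_{cd}-\M_{ac}\M_{bd}-\M_{ad}\M_{bc}
&=2\,(O_{ab|cd}-E_{ab|cd}).
\label{ebc}
\end{align}
\end{theo}

\rem{1} The hypothesis of \cite[Theorem 1]{Ciu} says exactly that the right hand side of \eqref{eba} is zero. If $a,c,b,d$ lie in this order on a face of a plane graph, then the right hand side of \eqref{ebc} is zero, which is Kuo's identity. Theorem \ref{tba} only makes explicit the bookkeeping in their proofs. What matters for us is that it holds in every graph.

\medskip
Summing condensation expressions over pairs of edges leads to two criteria. The first uses \eqref{eba} modulo two. For $y\in\{0,1\}^{E(G)}$, let $D_y$ be the orientation in which an edge $e$ points to its larger endpoint if $y_e=0$, and to its smaller endpoint if $y_e=1$.

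\begin{theo}
\label{tbb}
The graph $G$ is Pfaffian if and only if there is $y\in\{0,1\}^{E(G)}$ such that
\begin{equation}
\sum_{i<j<k<l}x_{ik}x_{jl}\left(\M_{ij}\M_{kl}+\M_{ik}\M_{jl}+\M_{il}\M_{jk}\right)
\equiv\M\sum_{uv\in E(G)}y_{uv}\,x_{uv}\M_{uv}\pmod2.
\label{ebd}
\end{equation}
For every such $y$ the orientation $D_y$ is Pfaffian.
\end{theo}

The second uses \eqref{ebb} modulo four. An {\it odd conformal bicycle} is a pair $\{C,C'\}$ of vertex-disjoint odd cycles such that $G\setminus(C\cup C')$ has a perfect matching. Set
\begin{equation}
B(G)=\sum_{\{ab,cd\}}x_{ab}x_{cd}\left(\M\,\M_{abcd}+\M_{ac}\M_{bd}+\M_{ad}\M_{bc}-\M_{ab}\M_{cd}\right),
\label{ebe}
\end{equation}
where the sum is over the unordered pairs of disjoint edges of $G$.

\begin{theo}
\label{tbc}
We have
\begin{equation}
B(G)\equiv2\sum_{\{C,C'\}}\ \sum_{\nu}\ x^Cx^{C'}(x^\nu)^2\pmod4,
\label{ebf}
\end{equation}
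where $\{C,C'\}$ ranges over the odd conformal bicycles of $G$, and $\nu$ over the perfect matchings of $G\setminus(C\cup C')$. If $G$ has a perfect matching, then $G$ is Birkhoff--von Neumann if and only if $B(G)\equiv0\pmod 4$.
\end{theo}

\rem{2} For $K_4$, let $p_1,p_2,p_3$ be the weights of the three perfect matchings. The left hand side of \eqref{ebd} is $x_{13}x_{24}\M$, so \eqref{ebd} holds with $y_{13}=1$ and all other $y_e=0$. Also $B(K_4)=4(p_1p_2+p_1p_3+p_2p_3)$. Thus $K_4$ is both Pfaffian and Birkhoff--von Neumann, as it should be.

\medskip
Two edges $ik$ and $jl$ are said to {\it cross} if $i<j<k<l$. Let $\cro(\mu)$ be the number of crossing pairs of edges in a matching $\mu$. We can now state our main results, in which $t\geq1$ is an integer that controls the error probability.

\begin{theo}
\label{tbd}
There is a randomized algorithm which, given any graph $G$, uses
\[
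O\big((m+t)(n^3+m^2)\log^2n\big)
\]
bit operations and either outputs an orientation of $G$ or declares that $G$ is not Pfaffian. The declaration is always correct. The probability that the algorithm outputs an orientation which is not Pfaffian is at most $2^{-t}$.

When $G$ is declared not to be Pfaffian, one can find in further polynomial time at most $m+1$ perfect matchings that cover each edge an even number of times, and whose values of $\cro$ have an odd sum.
\end{theo}

\begin{theo}
\label{tbe}
There is a randomized algorithm, running in time polynomial in $n$ and $t$, which given a graph $G$ with a perfect matching does the following. If $G$ is Birkhoff--von Neumann, it always says so. Otherwise, with probability at least $1-2^{-t}$, it outputs an odd conformal bicycle, which proves that $G$ is not Birkhoff--von Neumann. In particular, solid bricks can be recognized in randomized polynomial time.
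\end{theo}

\rem{3} Theorems \ref{tbd} and \ref{tbe} place the three recognition problems in co-RP. Hence they have circuits of polynomial size \cite{Adl}, and none of them is co-NP-hard unless $\mathrm{NP}=\mathrm{RP}$. The family of matchings in Theorem \ref{tbd} is a certificate of the kind introduced by Little \cite{LitOne}: by \eqref{eda} below, the product of their signs is $-1$ under every orientation.

\section{Proof of Theorem \ref{tba}}

Let $S$ be a subset of $\{a,b,c,d\}$ of even size, and let $\overline S$ be its complement in $\{a,b,c,d\}$. Superimpose a perfect matching $\mu$ of $G\setminus S$ and a perfect matching $\nu$ of $G\setminus\overline S$. A vertex of $S$ is covered only by $\nu$, a vertex of $\overline S$ only by $\mu$, and every other vertex by both. The result is therefore a configuration $\omega$, whose doubled edges are the edges of $\mu\cap\nu$, and $\wt(\omega)=x^\mu x^\nu$.

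Along each path the edges belong alternately to $\mu$ and to $\nu$. Hence $\omega$ has the following property:
\begin{equation}
\text{a path has odd length exactly when its ends are both in $S$ or both in $\overline S$.}
\label{eca}
\end{equation}

Conversely, let $\omega$ be a configuration satisfying \eqref{eca}. The edges of each path can be divided between $\mu$ and $\nu$ in exactly one way, those of each cycle in exactly two ways, and the doubled edges belong to both. So $\omega$ arises from $2^{\gamma(\omega)}$ pairs $(\mu,\nu)$. It follows that $\M(G\setminus S)\M(G\setminus\overline S)$ is the sum of $2^{\gamma(\omega)}\wt(\omega)$ over the configurations satisfying \eqref{eca}.

Taking for $S$ the sets $\emptyset$, $\{a,b\}$, $\{a,c\}$ and $\{a,d\}$, we obtain
\begin{align*}
\M\,\M_{abcd}&=O_{ab|cd}+O_{ac|bd}+O_{ad|bc},\\
\M_{ab}\M_{cd}&=O_{ab|cd}+E_{ac|bd}+E_{ad|bc},\\
\M_{ac}\M_{bd}&=E_{ab|cd}+O_{ac|bd}+E_{ad|bc},\\
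\M_{ad}\M_{bc}&=E_{ab|cd}+E_{ac|bd}+O_{ad|bc}.
\end{align*}
Equations \eqref{eba}--\eqref{ebc} are signed sums of these four. \epf

\section{Proof of Theorems \ref{tbb} and \ref{tbc}}

Let $K_y$ be the matrix of the orientation $D_y$, and write $y(\mu)=\sum_{e\in\mu}y_e$. The classical description of the signs in a Pfaffian by crossings (see e.g. \cite{Ste}) gives
\begin{equation}
\Pf K_y=\sum_\mu(-1)^{\cro(\mu)+y(\mu)}x^\mu.
\label{eda}
\end{equation}
Call $\mu$ {\it negative} for $y$ if $\cro(\mu)+y(\mu)$ is odd. Let $N_y=N_y(G)$ be the sum of $x^\mu$ over the negative perfect matchings. The sum with all signs positive and the signed sum again differ by twice the offending terms:
\begin{equation}
\M-\Pf K_y=2N_y.
\label{edb}
\end{equation}

\begin{lem}
\label{lda}
For every $y\in\{0,1\}^{E(G)}$ we have
\begin{equation}
N_y\equiv\sum_{i<j<k<l}x_{ik}x_{jl}\M_{ijkl}+\sum_{uv\in E(G)}y_{uv}\,x_{uv}\M_{uv}\pmod2.
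\label{edc}
\end{equation}
\end{lem}

{\it Proof.} The polynomial $x_{ik}x_{jl}\M_{ijkl}$ is the total weight of the perfect matchings that contain both $ik$ and $jl$. So the coefficient of $x^\mu$ in the first sum is $\cro(\mu)$. In the same way, its coefficient in the second sum is $y(\mu)$. \epf

{\it Proof of Theorem \ref{tbb}.} If $G$ has no perfect matching, then every orientation is Pfaffian. In this case \eqref{ebd} holds for every $y$, since by \eqref{eba} both sides vanish modulo two. Assume therefore that $\M\neq0$.

Reversing all the edges at one vertex changes the sign of every term in \eqref{eda}. Hence $G$ is Pfaffian if and only if $N_y=0$ for some $y$, and then $D_y$ is a Pfaffian orientation.

Multiply \eqref{edc} by $\M$. By \eqref{eba} we have
\[
\M\,\M_{ijkl}\equiv\M_{ij}\M_{kl}+\M_{ik}\M_{jl}+\M_{il}\M_{jk}\pmod 2.
\]
Therefore
\begin{equation}
\text{the difference of the two sides of \eqref{ebd} is congruent to $\M\,N_y$ modulo two.}
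\label{edd}
\end{equation}
All the coefficients of $\M$ and $N_y$ are $0$ or $1$, and polynomials over $\F_2$ form an integral domain. Thus \eqref{ebd} holds if and only if $N_y=0$. \epf

For Theorem \ref{tbc} we need the characterization due to Balas \cite{Bal}. We include a proof.

\begin{lem}
\label{ldb}
A graph with a perfect matching is Birkhoff--von Neumann if and only if it has no odd conformal bicycle.
\end{lem}

{\it Proof.} Given an odd conformal bicycle $\{C,C'\}$, put $z_e=1/2$ on the two cycles, $z_e=1$ on a perfect matching of the remaining vertices, and $z_e=0$ elsewhere. This point lies in \eqref{eab}. It vanishes on the edges leaving $C$, while every perfect matching contains such an edge. So it is not a convex combination of perfect matchings.

For the converse we use the standard fact \cite{Bali} that the support of a vertex of \eqref{eab} is a spanning subgraph whose components are single edges and odd cycles. Suppose $G$ is not Birkhoff--von Neumann. Then some such subgraph has at least one cycle. Choose one with the smallest positive number of cycles $C_1,\dots,C_h$, and let $\nu$ be the set of its single edges. As $n$ is even, so is $h$. We must show that $h=2$.

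Extend $\nu$ to a matching $\nu'$ by matching, along each $C_i$, all of its vertices but one. Superimpose $\nu'$ with a perfect matching $\mu$ of $G$. The uncovered vertex of $C_1$ is the end of an alternating path, whose other end is the uncovered vertex of a different cycle. This path contains a subpath $P$ that joins two different cycles $C_i$ and $C_j$ and has no interior vertex on any of the cycles.

Edges of $\nu'$ do not leave the cycles. So $P$ begins and ends with edges of $\mu$, and alternates between $\mu$ and $\nu$. Exchange the edges of $\nu$ on $P$ for those of $\mu$, and match the remaining vertices of $C_i$ and $C_j$ along these cycles. The result is a spanning subgraph of the same kind with $h-2$ cycles. By minimality, $h=2$. \epf

{\it Proof of Theorem \ref{tbc}.} By \eqref{ebb},
\begin{equation}
\frac12B(G)=\sum_{\{ab,cd\}}x_{ab}x_{cd}\left(E_{ab|cd}+O_{ac|bd}+O_{ad|bc}\right).
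\label{ede}
\end{equation}
Modulo two, only the configurations $\omega$ with $\gamma(\omega)=0$ contribute. None of the configurations in the summand contains $ab$ or $cd$, and we add these two edges to $\omega$.

If $\omega$ is counted by $E_{ab|cd}$, its two even paths close up into two odd cycles $C$ and $C'$. Its doubled edges form a perfect matching $\nu$ of the remaining vertices. Conversely, given $\{C,C'\}$ and $\nu$, any choice of one edge from each cycle gives exactly one such term. So the monomial $x^Cx^{C'}(x^\nu)^2$ occurs $|C|\,|C'|$ times, which is an odd number.

If $\omega$ is counted by $O_{ac|bd}$ or $O_{ad|bc}$, its two odd paths close up into a single cycle $C$, of some even length $2h$. The edges $ab$ and $cd$ then belong to the same one of the two perfect matchings of $C$. Conversely, given $C$ and a perfect matching $\nu$ of $G\setminus C$, any such pair of edges of $C$ gives exactly one term. So the monomial $x^C(x^\nu)^2$ occurs $2\binom h2$ times, which is an even number.

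This proves \eqref{ebf}. The monomials on its right hand side are distinct, since the edges with exponent one form $C\cup C'$ and those with exponent two form $\nu$. Thus $B(G)\equiv0\pmod4$ if and only if $G$ has no odd conformal bicycle. Lemma \ref{ldb} completes the proof. \epf

\section{Proof of Theorems \ref{tbd} and \ref{tbe}}

We test the two criteria at random points, as in Lov\'asz's test for perfect matchings \cite{Lov}. Let $q=2^r$ be the power of two with $2n\leq q<4n$. Find by trial division an irreducible polynomial $p(T)$ of degree $r$ over $\F_2$, and let $\F=\F_2[T]/(p)$. By the Schwartz--Zippel lemma \cite{Sch}, a non-zero polynomial over $\F_2$ of degree at most $n$ vanishes at a uniformly random point of $\F^{E(G)}$ with probability at most
\begin{equation}
n/q\leq1/2.
\label{eea}
\end{equation}
We also use the fact that the Pfaffian of an $n\times n$ alternating matrix over any commutative ring can be computed with polynomially many ring operations, without divisions \cite{MSV}\cite{Rote}.

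\medskip
{\it Proof of Theorem \ref{tbd}.} For $\xi\in\F^{E(G)}$, let $X$ be the symmetric matrix whose entries are $\xi_{uv}$ on the edges and $0$ elsewhere. In characteristic two $X$ is alternating, and its Pfaffian is $\M(\xi)$. So $X$ is invertible if and only if $\M(\xi)\neq0$. In that case the cofactor formula for Pfaffians shows that $\Gamma=X^{-1}$ has entries
\[
\Gamma_{uv}=\M_{uv}(\xi)/\M(\xi),\qquad u\neq v.
\]
Evaluating \eqref{ebd} at $\xi$ and dividing by $\M(\xi)^2$, we get
\begin{equation}
\sum_{i<j<k<l}X_{ik}X_{jl}\left(\Gamma_{ij}\Gamma_{kl}+\Gamma_{ik}\Gamma_{jl}+\Gamma_{il}\Gamma_{jk}\right)
=\sum_{uv\in E(G)}y_{uv}\,X_{uv}\Gamma_{uv}.
\label{eeb}
\end{equation}
Written in a basis of $\F$ over $\F_2$, this is a system of $r$ linear equations for $y\in\F_2^{E(G)}$.

The algorithm chooses $m+t$ independent, uniformly random points $\xi$, and discards those for which $X$ is singular. It collects the equations \eqref{eeb} for all the others. If this system has no solution, it declares that $G$ is not Pfaffian. Otherwise it outputs $D_y$ for some solution $y$.

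If $G$ is Pfaffian, then by Theorem \ref{tbb} some $y$ satisfies \eqref{ebd}, and hence all the collected equations. So the declaration is always correct.

Now fix $y$ such that $D_y$ is not Pfaffian. Then $N_y\neq0$ and $\M\neq0$, so $\M\,N_y$ is non-zero modulo two, and has degree $n$. By \eqref{edd}, a point $\xi$ rules out $y$ unless $\M(\xi)N_y(\xi)=0$. By \eqref{eea}, the probability that $y$ survives all the points is at most $2^{-m-t}$. There are at most $2^m$ such vectors $y$, so the probability that any of them survives is at most $2^{-t}$.

We next bound the running time. For each point, inverting $X$ takes $O(n^3)$ field operations. So does evaluating the left hand side of \eqref{eeb}. Indeed, for fixed $j<k$ its first two terms contribute
\[
\Big(\sum_{i<j}X_{ik}\Gamma_{ij}\Big)\Big(\sum_{l>k}X_{jl}\Gamma_{kl}\Big)
+\Big(\sum_{i<j}X_{ik}\Gamma_{ik}\Big)\Big(\sum_{l>k}X_{jl}\Gamma_{jl}\Big),
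\]
and for fixed $i<j$ its third term contributes
\[
\sum_{l>j}X_{jl}\Gamma_{il}\sum_{j<k<l}X_{ik}\Gamma_{jk}.
\]
Each of these takes $O(n)$ operations, the last one by keeping a running inner sum. A field operation costs $O(\log^2n)$ bit operations. Gaussian elimination on at most $(m+t)r$ equations in $m$ unknowns over $\F_2$ costs $O((m+t)rm^2)$. This gives the stated bound.

It remains to construct the certificate. We first show that if $N_y(G)$ is non-zero at a point $\xi$, then a perfect matching that is negative for $y$ can be found in polynomial time. For any spanning subgraph $H$, Lemma \ref{lda} expresses the value of $N_y(H)$ at $\xi$ through Pfaffians over $\F$. For any vertex $v$ we have
\[
N_y(H)=\sum_{e\ni v}N_y(H^e),
\]
where $H^e$ is obtained from $H$ by deleting all the edges at $v$ other than $e$. Start with $H=G$, and go through the vertices one by one, each time replacing $H$ by some $H^e$ for which $N_y(H^e)$ is non-zero at $\xi$. At the end all degrees are at most one and $N_y(H)\neq0$. So $H$ is a negative perfect matching.

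Suppose the collected system has no solution. We build a list $\mathcal L$ of perfect matchings, starting from the empty list. As long as the equations
\begin{equation}
y(\mu)\equiv\cro(\mu)\pmod2,\qquad\mu\in\mathcal L,
\label{eec}
\end{equation}
are consistent, choose a solution $y$. It violates \eqref{eeb} at one of the retained points $\xi$, and there $N_y(\xi)\neq0$ by \eqref{edd}. Find a matching that is negative for $y$, and add it to $\mathcal L$.

The new equation is not a consequence of the earlier ones, since $y$ violates it. Each step therefore either raises the rank of \eqref{eec} or makes it inconsistent. After at most $m+1$ steps the system is inconsistent, and Gaussian elimination finds a subset of its equations that adds up to $0\equiv1$. The corresponding matchings cover each edge an even number of times, and their values of $\cro$ have an odd sum. \epf

To test Theorem \ref{tbc} we have to count matchings modulo four. Lift $p$ to a monic polynomial over $\Z/4\Z$, and let $R=(\Z/4\Z)[T]/(p)$. Then $R$ is a free $\Z/4\Z$-module and $R/2R=\F$. In particular,
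\begin{equation}
\text{for $\rho\in R$ we have $2\rho=0$ if and only if the image of $\rho$ in $\F$ is zero.}
\label{eed}
\end{equation}
The next lemma is a version of a result of Hirai and Namba \cite{HN}. Here it follows at once from Lemma~\ref{lda}.

\begin{lem}
\label{lea}
For any subgraph $H$ of $G$ with an even number of vertices, the value of $\M(H)$ at a point of $R^{E(G)}$ can be computed in polynomial time.
\end{lem}

{\it Proof.} Write $\Pf_0(H)$ for the Pfaffian of $H$ when every edge points to its larger endpoint. It is congruent to $\M(H)$ modulo two. Applying \eqref{edb} and \eqref{edc} to $H$ with $y=0$, we obtain
\[
\M(H)\equiv\Pf_0(H)+2\sum x_{ik}x_{jl}\Pf_0(H\setminus\{i,j,k,l\})\pmod4,
\]
where the sum is over the crossing pairs of edges $ik$, $jl$ of $H$. The right hand side involves $O(m^2)$ Pfaffians, and each can be evaluated in $R$ in polynomial time. \epf

{\it Proof of Theorem \ref{tbe}.} Let $H$ be a spanning subgraph of $G$, not necessarily having a perfect matching. We test it for an odd conformal bicycle as follows. Choose a uniformly random point of $R^{E(G)}$, and evaluate $B(H)$ there, using \eqref{ebe} and Lemma~\ref{lea}.

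If $H$ has no odd conformal bicycle, the value is zero by \eqref{ebf}. If it has one, then $B(H)/2$ is a polynomial of degree $n$ that is non-zero modulo two. The image of our point in $\F^{E(G)}$ is uniformly random. So by \eqref{eea} and \eqref{eed} the value of $B(H)$ is non-zero with probability at least $1/2$. Repeating this $t+\lceil\log_2(m+1)\rceil$ times gives a test that never reports a bicycle falsely, and misses an existing one with probability at most $2^{-t}/(m+1)$.

Apply the test to $G$. If it reports no bicycle, answer that $G$ is Birkhoff--von Neumann. By Lemma \ref{ldb}, this answer is always given when it is true.

Otherwise go through the edges once, deleting an edge whenever the test reports that the remaining spanning subgraph still has an odd conformal bicycle. We make $m+1$ tests in all, so with probability at least $1-2^{-t}$ none of them errs. In that case the final subgraph has an odd conformal bicycle, but loses this property when any edge is deleted. It therefore consists of two disjoint odd cycles and a perfect matching of the other vertices, and we output the two cycles.

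The last assertion follows from the theorem of \cite{CLM} that a brick is solid if and only if it is Birkhoff--von Neumann. \epf

\rem{4} The same test applies to the individual remainders in Theorem \ref{tba}. Distinct configurations have distinct weights, and the cycles of a configuration can be replaced by doubled edges without changing its paths. So the right hand side of \eqref{eba} or \eqref{ebc} is non-zero modulo four exactly when some configuration contributes to it. From \eqref{eba} we obtain a randomized polynomial time test for the hypothesis of \cite[Theorem 1]{Ciu}. From \eqref{ebc} we obtain one for the existence of disjoint paths from $a$ to $b$ and from $c$ to $d$ whose removal leaves a graph with a perfect matching. For bipartite graphs, a problem of the latter kind was solved deterministically by Giannopoulou and Wiederrecht \cite{GW}.

\section{Concluding remarks}

We have shown that Pfaffian graphs, Birkhoff--von Neumann graphs and solid bricks can be recognized in randomized polynomial time, with no restriction on the input. In each case the obstructions are enumerated by half the difference between two sums over matchings, and this difference can be evaluated modulo four. For Birkhoff--von Neumann graphs it is built directly from the parity classes of superpositions in Ciucu's condensation. For Pfaffian graphs it is the difference \eqref{edb}, and Ciucu's identity, which holds modulo two in every graph, reduces it to the entries of one inverse matrix.

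We have not obtained deterministic algorithms, nor shown that these problems are in NP. By Theorems \ref{tbb} and \ref{tbc}, it would suffice to derandomize the identity tests for \eqref{ebd} and \eqref{ebf}.

The method also stops short of the companion problem in \cite{CKWL}, which asks for two disjoint {\it even} cycles whose removal leaves a perfect matching. Modulo two, \eqref{ebc} determines only the sum $O_{ab|cd}+E_{ab|cd}$. Summing over all pairs of marked edges cancels the even cycles and keeps the odd ones, and we do not know how to achieve the opposite.

\begin{thebibliography}{99}

\bibitem{Adl} L. Adleman, Two theorems on random polynomial time, Proc. 19th FOCS (1978), 75--83.

\bibitem{Bal} E. Balas, Integer and fractional matchings, Ann. Discrete Math. 11 (1981), 1--13.

\bibitem{Bali} M. L. Balinski, Integer programming: methods, uses, computation, Management Sci. 12 (1965), 253--313.

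\bibitem{BH} A. Bj\"orklund and T. Husfeldt, Shortest two disjoint paths in polynomial time, SIAM J. Comput. 48 (2019), 1698--1710.

\bibitem{BHK} A. Bj\"orklund, T. Husfeldt and P. Kaski, The shortest even cycle problem is tractable, Proc. 54th STOC (2022), 117--130.

\bibitem{CKWL} M. H. de Carvalho, N. Kothari, X. Wang and Y. Lin, Birkhoff--von Neumann graphs that are PM-compact, SIAM J. Discrete Math. 34 (2020), 1769--1790.

\bibitem{CLM} M. H. de Carvalho, C. L. Lucchesi and U. S. R. Murty, The perfect matching polytope and solid bricks, J. Combin. Theory Ser. B 92 (2004), 319--324.

\bibitem{Ciu} M. Ciucu, Symmetries of shamrocks IV: The self-complementary case, arXiv:1906.02022.

\bibitem{FL} I. Fischer and C. H. C. Little, A characterisation of Pfaffian near bipartite graphs, J. Combin. Theory Ser. B 82 (2001), 175--222.

\bibitem{GW} A. C. Giannopoulou and S. Wiederrecht, Two disjoint alternating paths in bipartite graphs, arXiv preprint, 2021.

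\bibitem{HN} H. Hirai and H. Namba, Shortest $(A+B)$-path packing via hafnian, Algorithmica 80 (2018), 2478--2491.

\bibitem{Kas} P. W. Kasteleyn, Graph theory and crystal physics, in: Graph Theory and Theoretical Physics, Academic Press, 1967, 43--110.

\bibitem{KuoOne} E. H. Kuo, Applications of graphical condensation for enumerating matchings and tilings, Theoret. Comput. Sci. 319 (2004), 29--57.

\bibitem{KuoTwo} E. H. Kuo, Graphical condensation generalizations involving Pfaffians and determinants, arXiv:math/0605154.

\bibitem{LitOne} C. H. C. Little, Kasteleyn's theorem and arbitrary graphs, Canad. J. Math. 25 (1973), 758--764.

\bibitem{LitTwo} C. H. C. Little, A characterization of convertible $(0,1)$-matrices, J. Combin. Theory Ser. B 18 (1975), 187--208.

\bibitem{Lov} L. Lov\'asz, On determinants, matchings, and random algorithms, in: Fundamentals of Computation Theory, Akademie-Verlag, 1979, 565--574.

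\bibitem{LM} C. L. Lucchesi and U. S. R. Murty, Perfect Matchings: A Theory of Matching Covered Graphs, Springer, 2024.

\bibitem{MSV} M. Mahajan, P. R. Subramanya and V. Vinay, The combinatorial approach yields an NC algorithm for computing Pfaffians, Discrete Appl. Math. 143 (2004), 1--16.

\bibitem{McC} W. McCuaig, P\'olya's permanent problem, Electron. J. Combin. 11 (2004), R79.

\bibitem{ML} A. A. A. Miranda and C. L. Lucchesi, A polynomial time algorithm for recognizing near-bipartite Pfaffian graphs, Electron. Notes Discrete Math. 30 (2008), 171--176.

\bibitem{NT} S. Norine and R. Thomas, Minimally non-Pfaffian graphs, J. Combin. Theory Ser. B 98 (2008), 1038--1055.

\bibitem{RST} N. Robertson, P. D. Seymour and R. Thomas, Permanents, Pfaffian orientations, and even directed circuits, Ann. of Math. 150 (1999), 929--975.

\bibitem{Rote} G. Rote, Division-free algorithms for the determinant and the Pfaffian: algebraic and combinatorial approaches, Lecture Notes in Comput. Sci. 2122 (2001), 119--135.

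\bibitem{Sch} J. T. Schwartz, Fast probabilistic algorithms for verification of polynomial identities, J. ACM 27 (1980), 701--717.

\bibitem{Ste} J. R. Stembridge, Nonintersecting paths, Pfaffians, and plane partitions, Adv. Math. 83 (1990), 96--131.

\bibitem{Tho} R. Thomas, A survey of Pfaffian orientations of graphs, Proc. International Congress of Mathematicians (Madrid, 2006), Vol. III, 963--984.

\bibitem{Val} L. G. Valiant, The complexity of computing the permanent, Theoret. Comput. Sci. 8 (1979), 189--201.

\bibitem{VY} V. V. Vazirani and M. Yannakakis, Pfaffian orientations, 0-1 permanents, and even cycles in directed graphs, Discrete Appl. Math. 25 (1989), 179--190.

\end{thebibliography}

\end{document}
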